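# Finding Labelings for Unique Games in Time $\exp(n^{O(\varepsilon)})$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $n$-variable unique games of value $1-\varepsilon$ can be distinguished from those of value $\varepsilon$ in time $\exp(n^{O(\varepsilon)})$, for every small constant $\varepsilon$ and alphabets of polynomial size. The best previous bound known to us is $\exp(n^{O(\varepsilon^{1/3})})$, from the algorithm of Arora, Barak, and Steurer (FOCS 2010) and its refinements.

More generally, in time $\exp(\tilde O(n^\beta))$ we find a labeling of value $1-O(\sqrt{\varepsilon\log(2/\beta)/\beta})$, improving on $1-O(\sqrt{\varepsilon/\beta^3})$. For satisfiable $d$-to-$d$ games we reach value $d^{-O(\log(2/\beta)/\beta)}$ in the same time, improving on $d^{-O(1/\beta^2)}$.

Our starting point is the tensoring argument by which Buhai, Hua, Steurer, and Vári-Kakas bound the bottom threshold rank of a graph by its top threshold rank. A matrix-valued form of it controls the correlations in a semidefinite relaxation with no loss in the alphabet size. We apply it to a reweighting of the constraint graph that has small threshold rank and is obtained in a single step, without recursive decomposition.

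## 1 Introduction

A unique game asks for a labeling of $n$ variables by $k$ labels that satisfies as many as possible of a list of bijective constraints on pairs. Khot [Kho02] singled out the problem of distinguishing value $1-\varepsilon$ from value $\varepsilon$, and many tight inapproximability results rest on its hardness. Known polynomial-time algorithms need $\varepsilon$ to be small in terms of $k$ or $n$ (see, e.g., [CMM06]).

Arora, Barak, and Steurer [ABS15] showed that the problem can nevertheless be solved in subexponential time. In the sharpened form of Steurer [Ste10a], their algorithm finds a labeling of value $1-O(\sqrt{\varepsilon/\beta^3})$ in time $\exp(O(kn^\beta))$. Barak, Raghavendra, and Steurer [BRS11] obtained the resulting exponent $O(\varepsilon^{1/3})$ within the Lasserre hierarchy, and Guruswami and Sinop [GS11] improved the dependence on $k$. Steurer [Ste10b] extended the approach to $d$-to-1 games, and Hopkins, Schramm, and Trevisan [HST20] to linear programming hierarchies.

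**Small-set expansion vs unique games.** For the closely related small-set expansion problem, [ABS15] achieves time $\exp(n^{O(\varepsilon)})$. For unique games, the algorithms above must first decompose the constraint graph into parts with few large eigenvalues, and this step is responsible for the weaker exponent. To our knowledge, it has been open since 2010 whether unique games also admit an exponent linear in $\varepsilon$. We show that they do.

### Results

Running times omit a factor polynomial in the input size.

**Algorithms for unique games.**

**Theorem 1.1** (Unique games, see Theorem 7.1 for full version). *For every $\beta\in(0,1]$, there is an algorithm with running time $(nk)^{O(n^\beta\log k)}$ that, given a unique game of value at least $1-\varepsilon$ with $\varepsilon\le 1/256$, outputs a labeling of value at least*
$$\max\left\{1-O\Big(\sqrt{\tfrac{\varepsilon\log(2/\beta)}{\beta}}\Big),\ \ \tfrac18\exp\Big(-O\big(\tfrac{\varepsilon\log(2/\beta)}{\beta}\big)\Big)\right\}.$$

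Taking $\beta$ to be a large multiple of $\varepsilon$, of $\varepsilon\log(1/\varepsilon)$, or of $C^{-2}\log C$ gives the following.

**Corollary 1.2** (Running times). *Let $\varepsilon>0$ be a small enough constant and let $k\le n^{O(1)}$. Given a unique game of value at least $1-\varepsilon$, one can find a labeling of value at least*

1. *$\sqrt\varepsilon/8>\varepsilon$ in time $\exp(n^{O(\varepsilon)})$,*
2. *$1/2$ in time $\exp(n^{O(\varepsilon\log(1/\varepsilon))})$,*
3. *$1-C\sqrt\varepsilon$ in time $\exp(n^{O(C^{-2}\log C)})$, for every large enough constant $C$.*

The previous exponents were $O(\varepsilon^{1/3})$ for the first two items and $O(C^{-2/3})$ for the third. Under the Exponential Time Hypothesis, the first item forces any polynomial-time reduction from $N$-variable 3-SAT to the $(1-\varepsilon,\varepsilon)$ problem to produce $N^{\Omega(1/\varepsilon)}$ variables.

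For the target value $1/2$ we fall short of a linear exponent by the factor $\log(1/\varepsilon)$. Remark 5.4 shows where this factor comes from. We prove no lower bounds.

**Algorithms for $d$-to-$d$ games.** In a $d$-to-$d$ constraint, each label of either variable is compatible with at most $d$ labels of the other.

**Theorem 1.3** ($d$-to-$d$ games, see Theorem 7.2 for full version). *For every $\beta\in(0,1]$, given a $d$-to-$d$ game of value at least $c$, one can find a labeling of value $(c/2d)^{O(\log(2/\beta)/\beta)}$ in time $(nk)^{O(m)}$, where $m=(2d/c)^{O(1)}n^\beta\log k$.*

For satisfiable games with $d\geq 2$, the earlier guarantee was $d^{-O(1/\beta^2)}$ [Ste10b]. For 2-to-2 games with soundness $s$, which are NP-hard by the line of work completed in [KMS18], the exponent of $n$ thus drops from $O(1/\sqrt{\log(1/s)})$ to $O(\log\log(1/s)/\log(1/s))$.

## 2 Techniques

The *threshold rank* of a graph at $\tau$ is the number of eigenvalues of its random walk that are at least $\tau$.

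**Relating correlations to positive eigenvalues.** Buhai, Hua, Steurer, and Vári-Kakas [BHSV25] show that many negative eigenvalues force many positive ones. They embed each vertex $x$ as a vector $\psi_x$ using the bottom eigenvectors and pass to $\psi_x^{\otimes2}/\|\psi_x\|$. This map keeps lengths, forgets signs, and does not increase the correlation between independent vertices. By Cauchy–Schwarz, it at worst squares the correlation along edges. The new embedding therefore witnesses large threshold rank. As they note, normalized tensoring goes back to [KV05, AKK+08].

In a game, a vertex carries a matrix $\Psi_x$ with one column per label, and what has to be forgotten is a relabeling. We apply the same map to each principal direction of $\Psi_x$, which produces $(\Psi_x\Psi_x^\top)^{1/2}$. All the properties above survive, with nuclear norms in place of absolute values (Theorem 4.1). Related inequalities appear in [BRS11, GS11, AHRS25]. The form we need holds at every threshold, applies to arbitrary constraints, and does not involve $k$.

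**Why did earlier algorithms lose more?** A graph with threshold rank above $n^\beta$ at $1-\lambda$ has a set of relative size $n^{-\Omega(\beta)}$ and expansion $O(\sqrt{\lambda/\beta})$ [ABS15, Ste10a]. Cutting off such sets takes about $1/\beta$ levels of recursion, so a $\sqrt{\lambda/\beta^3}$ fraction of the edges is lost. Since $\lambda$ must exceed $\varepsilon$, this requires $\beta\gtrsim\varepsilon^{1/3}$.

**Localizing in one step.** Let $B$ be the normalized adjacency matrix. We maximize $\langle g,Bg\rangle$ over the unit sphere of $\ell_p$, with $p$ slightly less than $2$, and reweight each edge $xy$ by $g(x)g(y)$. The maximum is close to $\|B\|$ because $p$ is close to $2$. Optimality of $g$ says that the reweighted graph is hypercontractive, and this bounds its threshold rank (Theorem 5.1).

The extremal problem is the $p$-spectral radius (see [Nik14]), and bounding return probabilities by hypercontractivity is classical (see [DS96]). We have not seen them combined to replace the decomposition of [ABS15].

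**Rounding without knowing the piece.** The vector $g$ may be hard to compute, but it appears only in the analysis. It shows that conditioning a Lasserre solution on a few labels gives a labeling whose satisfied constraints form a graph with a large top eigenvalue. The algorithm tries all such conditionings. A Cheeger sweep then extracts a well-labeled set, which we remove before repeating, as in Trevisan's algorithm for MAX CUT [Tre12].

## 3 Definitions and notation

We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, and $\|\cdot\|_*$ for the nuclear norm. Throughout, $n,k\ge2$, $\beta\in(0,1]$, and
$$K:=\frac{128\ln(2/\beta)}{\beta}\ \ge\ 64 .$$

Let $\nu$ be a symmetric distribution on $V\times V$ with marginal $\mu$. Its *walk operator* $Pf(x)=\sum_y\nu(x,y)f(y)/\mu(x)$ is self-adjoint on $L^2(\mu)$, where vertices of measure zero are discarded. We write $\operatorname{rank}_{\ge\tau}(\nu)$ for the number of eigenvalues of $P$ that are at least $\tau$.

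**Definition 3.1** (Games). A *game* on $V$ is a distribution $w$ over constraints $\xi=(x,y,R)$, where $x\ne y$ and $R\in\{0,1\}^{k\times k}$. We assume without loss of generality that $w(x,y,R)=w(y,x,R^\top)$, and we call any function with this invariance *symmetric*. A labeling $\sigma:V\to[k]$ satisfies $\xi$ if $R(\sigma(x),\sigma(y))=1$. Its *value* is the weight it satisfies.

The game is *unique* if every $R$ is a permutation matrix. It has *width* $d\ge1$ if $\|R\|\le d$ for every $R$. In particular, $d$-to-$d$ games have width $d$.

Let $\pi$ be the distribution of $x$ under $w$, and discard vertices with $\pi(x)=0$. For a symmetric $[0,1]$-valued function $h$ on constraints, put
$$A[h](x,y):=\frac{\sum_R w(x,y,R)\,h(x,y,R)}{\sqrt{\pi(x)\pi(y)}} .$$
Then $A[1]$ is the normalized adjacency matrix, and $\|A[h]\|\le\|A[1]\|=1$. For a family $q=(q_x)$ of distributions on $[k]$, put $h_q(x,y,R):=q_x^\top Rq_y$. We identify a labeling with the corresponding family of point masses.

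**Definition 3.2** (Lasserre solutions). A *level-$m$ solution* consists of consistent distributions for the labels $(X_x)_{x\in Z}$ of all sets $Z$ of at most $2m$ vertices. The matrix $(\Pr[\alpha\wedge\alpha'])$, indexed by labelings $\alpha,\alpha'$ of at most $m$ vertices, must be positive semidefinite. We put $s(\xi):=\Pr[R(X_x,X_y)=1]$ and call $\mathbb E_w\,s$ the *value* of the solution.

Every labeling is a solution, and an optimal solution can be found in time $(nk)^{O(m)}$. As usual, we treat this computation and eigenvector computations as exact. Finite precision affects only the constants in Section 1.

Let $\alpha$ be a labeling of fewer than $m$ vertices with $\Pr[\alpha]>0$. Define $s^\alpha(\xi)$ by conditioning on $\alpha$, and let
$$q^\alpha_x(a):=\Pr[X_x=a\mid\alpha],\qquad C^\alpha_{xy}(a,a'):=\Pr[X_x=a,X_y=a'\mid\alpha]-q_x^\alpha(a)q_y^\alpha(a').$$
The block matrix $(C^\alpha_{xy})$ is positive semidefinite, as one sees by taking a Schur complement in the matrix of Definition 3.2. Moreover,
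$$\operatorname{Tr}C^\alpha_{xx}=1-\|q_x^\alpha\|^2,\qquad s^\alpha(\xi)=h_{q^\alpha}(\xi)+\langle R,C^\alpha_{xy}\rangle. \tag{3.1}$$

**Definition 3.3** (Candidates). Let $\sigma^\alpha(x)$ be a most likely label under $q^\alpha_x$. The *candidates* of a solution are the families $q^\alpha$ and $\sigma^\alpha$ for all $\alpha$ as above. There are $(nk)^{O(m)}$ of them.

## 4 Small top threshold rank implies small local correlation

**Theorem 4.1** (Local correlation). *Let $\nu$ be a symmetric distribution on $V\times V$ with marginal $\mu$, and suppose $\operatorname{rank}_{\ge\tau}(\nu)\le r$ for some $\tau\in[0,1]$. Let $(C_{xy})_{x,y\in V}$ be a positive semidefinite block matrix, and put*
$$U:=\mathbb E_{x\sim\mu}\operatorname{Tr}C_{xx},\qquad G:=\mathbb E_{(x,y)\sim\mu\otimes\mu}\|C_{xy}\|_*^2 .$$
*Then*
$$\big(\mathbb E_{(x,y)\sim\nu}\|C_{xy}\|_*\big)^2\le U\big(\tau U+(1-\tau)\sqrt{rG}\big).$$

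With $1\times1$ blocks and $C$ the Gram matrix of the bottom eigenvector embedding, this is the inequality between bottom and top threshold rank from [BHSV25]. The next lemma extends their witness construction to blocks.

**Lemma 4.2** (Construction of witness matrices). *There are matrices $Q_x$ such that, for all $x,y$,*
$$\|Q_x\|_F^2=\operatorname{Tr}C_{xx},\qquad 0\le\langle Q_x,Q_y\rangle\le\|C_{xy}\|_*,\qquad \|C_{xy}\|_*^2\le\langle Q_x,Q_y\rangle\,\|Q_x\|_F\|Q_y\|_F .$$

*Proof.* Write $C_{xy}=\Psi_x^\top\Psi_y$. Take a singular value decomposition $\Psi_x=O_x\Sigma_xN_x^\top$, where $O_x$ and $N_x$ have orthonormal columns, and let $Q_x:=O_x\Sigma_xO_x^\top$. The first claim is immediate.

Both $C_{xy}$ and $Q_xQ_y$ have the same nonzero singular values as $\Sigma_xO_x^\top O_y\Sigma_y$. Hence $\|C_{xy}\|_*=\|Q_xQ_y\|_*\ge\operatorname{Tr}(Q_xQ_y)$. This trace is nonnegative because $Q_x,Q_y\succeq0$, which gives the second claim.

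For the third, apply Hölder's inequality for Schatten norms, with exponents $4,2,4$, to the product $Q_x^{1/2}\cdot(Q_x^{1/2}Q_y^{1/2})\cdot Q_y^{1/2}$:
$$\|Q_xQ_y\|_*\le\|Q_x\|_F^{1/2}\,\operatorname{Tr}(Q_xQ_y)^{1/2}\,\|Q_y\|_F^{1/2}. \qquad\square$$

The last two claims are a known comparison between two notions of quantum fidelity (see [ANSV08]).

*Proof of Theorem 4.1.* We have $\mathbb E_\nu\|Q_x\|_F\|Q_y\|_F\le U$. So Lemma 4.2 and Cauchy–Schwarz give
$$\big(\mathbb E_\nu\|C_{xy}\|_*\big)^2\le U\cdot\mathbb E_\nu\langle Q_x,Q_y\rangle .$$

Define $M(x,y):=\sqrt{\mu(x)\mu(y)}\,\langle Q_x,Q_y\rangle$. Then $M\succeq0$, $\operatorname{Tr}M=U$, and $\|M\|_F^2\le G$. The matrix $\bar P(x,y):=\nu(x,y)/\sqrt{\mu(x)\mu(y)}$ has the same spectrum as the walk operator. Hence $\bar P\preceq\tau I+(1-\tau)\Pi$ for an orthogonal projection $\Pi$ of rank at most $r$. As in [BRS11, BHSV25], we conclude that
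$$\mathbb E_\nu\langle Q_x,Q_y\rangle=\langle\bar P,M\rangle\le\tau U+(1-\tau)\|\Pi\|_F\|M\|_F\le\tau U+(1-\tau)\sqrt{rG}. \qquad\square$$

## 5 Localizing graphs

In this section we show that every nonnegative symmetric matrix has a heavy piece of small threshold rank.

**Theorem 5.1** (Localization). *Let $B\ne0$ be a symmetric matrix with nonnegative entries and at most $n$ rows. Let $\kappa\in(0,1)$ and $p:=2/(1+\kappa)$. Let $g$ maximize $\langle g,Bg\rangle$ subject to $g\ge0$ and $\sum_xg(x)^p=1$, and let $\Lambda$ be the maximum. Then:*

1. *$\Lambda\ge n^{-\kappa}\|B\|$;*
2. *$\nu(x,y):=g(x)B(x,y)g(y)/\Lambda$ is a symmetric distribution with marginal $\mu(x)=g(x)^p$;*
3. *its walk operator satisfies $\operatorname{Tr}P^{2t}\le2\,n^{\exp(-2\kappa t)}$ for every integer $t\ge1$.*

Since $\operatorname{rank}_{\ge\tau}(\nu)\le\tau^{-2t}\operatorname{Tr}P^{2t}$, the choice $t=\lceil\ln(2/\beta)/(2\kappa)\rceil$ gives the following.

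**Corollary 5.2** (Rank of the piece). *For every $\tau\in(0,1]$,*
$$\operatorname{rank}_{\ge\tau}(\nu)\le2\,\tau^{-2-\ln(2/\beta)/\kappa}\,n^{\beta/2}.$$

We first prove items 1 and 2, together with a hypercontractive inequality. Let $p'=2/(1-\kappa)$ be the exponent conjugate to $p$.

**Lemma 5.3** (Hypercontractivity of the piece). *Items 1 and 2 hold, and $\|Pf\|_{L^{p'}(\mu)}\le2^\kappa\|f\|_{L^p(\mu)}$ for every complex function $f$.*

*Proof.* By Perron–Frobenius, there is a unit vector $v\ge0$ with $\langle v,Bv\rangle=\|B\|$. It satisfies $\|v\|_{\ell_p}^2\le n^{2/p-1}=n^\kappa$, which gives item 1.

If $g(x)>0$, the derivative of $\langle g,Bg\rangle/\|g\|_{\ell_p}^2$ with respect to $g(x)$ vanishes. Thus $(Bg)(x)=\Lambda g(x)^{p-1}$, which gives item 2.

For every $u\ge0$, optimality of $g$ yields
$$\langle u,Pu\rangle_\mu=\frac{\langle gu,B(gu)\rangle}{\Lambda}\le\|gu\|_{\ell_p}^2=\|u\|_{L^p(\mu)}^2 .$$
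Let $f_1,f_2\ge0$ have norm $1$ in $L^p(\mu)$, and put $u:=(f_1^p+f_2^p)^{1/p}\ge(f_1^2+f_2^2)^{1/2}$. By Cauchy–Schwarz, $u(x)u(y)\ge f_1(x)f_2(y)+f_2(x)f_1(y)$. Therefore
$$2\langle f_1,Pf_2\rangle_\mu\le\langle u,Pu\rangle_\mu\le2^{2/p}=2^{1+\kappa}.$$
The inequality follows by duality and $|Pf|\le P|f|$. $\square$

*Proof of Theorem 5.1.* It remains to prove item 3. Write $\|\cdot\|_{(\gamma)}$ for the norm of $L^{1/(1-\gamma)}(\mu)$, and let $\Gamma:=\frac{1+\kappa}{1-\kappa}\ge e^{2\kappa}$.

The operator $P$ is a contraction for $\|\cdot\|_{(0)}$. By Lemma 5.3, it has norm at most $2^\kappa$ from $\|\cdot\|_{((1-\kappa)/2)}$ to $\|\cdot\|_{((1+\kappa)/2)}$. The Riesz–Thorin theorem, with parameter $2\gamma/(1-\kappa)$, gives
$$\|Pf\|_{(\Gamma\gamma)}\le2^{\Gamma\gamma-\gamma}\|f\|_{(\gamma)}\qquad\text{for }0\le\gamma\le\tfrac{1-\kappa}2 .$$
Put $\gamma_0:=\Gamma^{-t}/2$ and apply this with $\gamma=\Gamma^i\gamma_0$ for $i=0,\dots,t-1$. All these values are at most $1/(2\Gamma)\le(1-\kappa)/2$. The exponents telescope, so
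$$\|P^tf\|_{L^2(\mu)}\le\sqrt2\,\|f\|_{(\gamma_0)} .$$

The function $u_x:=\mathbf 1_x/\mu(x)$ has $\|u_x\|_{(\gamma_0)}=\mu(x)^{-\gamma_0}$, and the functions $\sqrt{\mu(x)}\,u_x$ form an orthonormal basis of $L^2(\mu)$. By concavity,
$$\operatorname{Tr}P^{2t}=\sum_x\mu(x)\|P^tu_x\|_{L^2(\mu)}^2\le2\sum_x\mu(x)^{1-2\gamma_0}\le2n^{2\gamma_0}.$$
Finally, $2\gamma_0\le e^{-2\kappa t}$. $\square$

**Remark 5.4** (The logarithmic factor). Let $B$ be the noise operator on $\{0,1\}^\ell$ with correlation $1/\Gamma=p-1$. By Bonami's inequality, the constant vector is a maximizer, so the piece is the whole cube. For $j=\gamma\ell$, it has at least $\binom\ell j\ge n^{\gamma\log_2(1/\gamma)}$ eigenvalues that are at least $\Gamma^{-j}$. Hence the logarithm in Corollary 5.2 cannot be removed for this choice of piece.

## 6 Recovering partial labelings

The next theorem produces one good candidate. It covers games of value close to $1$ and games of small value with the same parameters.

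**Theorem 6.1** (Existence of a good candidate). *Consider a game on at most $n$ vertices and a level-$m$ solution of value at least $e^{-b}$, where*
$$0<Kb<\ln n\qquad\text{and}\qquad m\ge256\,e^{140b}\,n^\beta\ln k .$$
*Suppose that either*

- *(i) the game is unique and $b\le1/64$, or*
- *(ii) the game has width $d$ and $b\ge\ln(2d)$.*

*Then some candidate $q$ satisfies $\|A[h_q]\|\ge e^{-3Kb}$.*

The proof combines Theorem 4.1 with two lemmas. The first finds a piece on which the solution still has large value.

**Lemma 6.2** (A piece of the game). *In the setting of Theorem 6.1, let $\tau:=e^{-64b}$ and $r:=2e^{128b}n^\beta$. There is a symmetric distribution $\nu$ on constraints, with vertex marginal $\mu$, such that:*

- *(a) the induced distribution on pairs has $\operatorname{rank}_{\ge\tau}(\nu)\le r$;*
- *(b) $\mathbb E_\nu\,s\ge e^{-2b}$;*
- *(c) for all symmetric $h$ with values in $[0,1]$ and all $F:V\to\mathbb R_{\ge0}$,*
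$$\mathbb E_\nu\big[h(\xi)F(x)F(y)\big]\le e^{2Kb}\,\|A[h]\|\cdot\mathbb E_\mu F^2 .$$

The second is the conditioning lemma of [BRS11, RT12], proved in Appendix A for completeness.

**Lemma 6.3** (Conditioning). *For every level-$m$ solution and every distribution $\mu$ on $V$, there is a set $Z$ of fewer than $m$ vertices such that, for $\alpha$ drawn from the local distribution on $Z$,*
$$\mathbb E_\alpha\,\mathbb E_{(x,y)\sim\mu\otimes\mu}\|C^\alpha_{xy}\|_*^2\le\frac{2\ln k}{m}.$$

*Proof of Theorem 6.1.* Take $\nu,\mu,\tau,r$ from Lemma 6.2 and $\alpha$ from Lemma 6.3. Let $U_\alpha$ and $G_\alpha$ be the quantities of Theorem 4.1 for $C^\alpha$. Put $L_\alpha:=\mathbb E_\nu\|C^\alpha_{xy}\|_*$ and $\delta_\alpha:=\sqrt{rG_\alpha}$. Then $U_\alpha\le1$ and
$$L_\alpha^2\le U_\alpha\big(\tau U_\alpha+(1-\tau)\delta_\alpha\big),\qquad\mathbb E_\alpha\delta_\alpha\le\sqrt{\frac{2r\ln k}{m}}\le\frac{e^{-6b}}8 . \tag{6.1}$$
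Note also that $\mathbb E_\alpha s^\alpha=s$.

**Case (i).** Let $\eta_\alpha:=1-\mathbb E_\nu s^\alpha$. By (b), $\mathbb E_\alpha\eta_\alpha\le2b$. For a permutation matrix $R$,
$$h_{q^\alpha}(\xi)\le\tfrac12\big(\|q^\alpha_x\|^2+\|q^\alpha_y\|^2\big)\qquad\text{and}\qquad\langle R,C^\alpha_{xy}\rangle\le\|C^\alpha_{xy}\|_* .$$
So (3.1) gives $U_\alpha-\eta_\alpha\le L_\alpha$. On the other hand, (6.1) and the AM–GM inequality give
$$L_\alpha\le U_\alpha-\tfrac{1-\tau}2\,(U_\alpha-\delta_\alpha).$$
Hence $U_\alpha\le\delta_\alpha+2\eta_\alpha/(1-\tau)$. Since $64b\le1$, we have $1-\tau\ge32b$, and so
$$\mathbb E_\alpha U_\alpha\le\tfrac18+\tfrac18=\tfrac14 .$$

Define $\varphi_x(a):=\max\{2q^\alpha_x(a)-1,0\}$ and $F_\alpha(x):=\|\varphi_x\|$. The vector $\varphi_x$ is supported on the single label $\sigma^\alpha(x)$. As $\max_aq^\alpha_x(a)\ge\|q^\alpha_x\|^2$, we have $\mathbb E_\mu F_\alpha\ge1-2U_\alpha$. Therefore $\mathbb E_\alpha\mathbb E_\mu F_\alpha\ge1/2$, and so $\mathbb E_\alpha\mathbb E_\mu F_\alpha^2\ge1/4$.

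For a constraint $\xi=(x,y,R)$, the vector $q^\alpha_x-Rq^\alpha_y$ is the conditional mean of $\mathbf 1_{X_x}-R\mathbf 1_{X_y}$. By the Lipschitz bound and Jensen's inequality,
$$\|\varphi_x-R\varphi_y\|^2\le4\|q^\alpha_x-Rq^\alpha_y\|^2\le8\,(1-s^\alpha(\xi)).$$
Since $\langle\varphi_x,R\varphi_y\rangle=h_{\sigma^\alpha}(\xi)F_\alpha(x)F_\alpha(y)$, it follows that
$$\mathbb E_\nu\big[h_{\sigma^\alpha}(\xi)F_\alpha(x)F_\alpha(y)\big]\ge\mathbb E_\mu F_\alpha^2-4\eta_\alpha .$$
Averaged over $\alpha$, the right side is at least
$$\mathbb E_\alpha\mathbb E_\mu F_\alpha^2-8b\ \ge\ (1-32b)\,\mathbb E_\alpha\mathbb E_\mu F_\alpha^2 .$$
We have $1-32b\ge e^{-64b}\ge e^{-Kb}$. Comparing with (c) gives $\max_\alpha\|A[h_{\sigma^\alpha}]\|\ge e^{-3Kb}$.

**Case (ii).** Here $b\ge\ln2$. By (6.1) and Jensen's inequality,
$$\mathbb E_\alpha L_\alpha\le\big(e^{-64b}+\tfrac18e^{-6b}\big)^{1/2}\le\tfrac12e^{-3b}.$$
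Also $\langle R,C^\alpha_{xy}\rangle\le d\,\|C^\alpha_{xy}\|_*$ and $d\le e^b/2$. So (3.1) and (b) give
$$\mathbb E_\alpha\mathbb E_\nu h_{q^\alpha}\ge e^{-2b}-\tfrac14e^{-2b}\ge e^{-Kb}.$$
Applying (c) with $F=1$ gives $\max_\alpha\|A[h_{q^\alpha}]\|\ge e^{-3Kb}$. $\square$

### 6.1 Choosing the piece

To keep the piece away from violated constraints, we weight each constraint by $s^K$ before localizing.

*Proof of Lemma 6.2.* Let $B:=A[s^K]$ and $\kappa:=Kb/\ln n\in(0,1)$. Testing $B$ on the unit vector $\sqrt\pi$ and using Jensen's inequality,
$$\|B\|\ge\mathbb E_w\,s^K\ge e^{-Kb}.$$
Theorem 5.1 provides $g$ with $\Lambda\ge n^{-\kappa}e^{-Kb}=e^{-2Kb}$. Define
$$\nu(\xi):=\frac{g(x)\,g(y)\,w(\xi)\,s(\xi)^K}{\Lambda\sqrt{\pi(x)\pi(y)}} .$$
On pairs, this is the distribution of Theorem 5.1. Its marginal is $\mu=g^p$, and $g^2\le\mu$ because $g\le1$ and $p\le2$.

For (a), note that $\tau^{-\ln(2/\beta)/\kappa}=n^{64\ln(2/\beta)/K}=n^{\beta/2}$, and apply Corollary 5.2.

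For (b), we have $s>0$ on the support of $\nu$, and Jensen's inequality gives
$$(\mathbb E_\nu\,s)^{-K}\le\mathbb E_\nu\,s^{-K}\le\frac{\langle g,A[1]g\rangle}{\Lambda}\le\frac1\Lambda\le e^{2Kb}.$$

For (c), use $s^K\le1$ to get
$$\mathbb E_\nu\big[h(\xi)F(x)F(y)\big]\le\frac{\langle gF,A[h](gF)\rangle}{\Lambda}\le\frac{\|A[h]\|}{\Lambda}\sum_xg(x)^2F(x)^2\le e^{2Kb}\|A[h]\|\,\mathbb E_\mu F^2. \qquad\square$$

## 7 Finding labelings

Theorems 1.1 and 1.3 follow by solving the relaxation and applying the two results below. In both, Algorithm 1 runs in time $(nk)^{O(m)}$.

**Theorem 7.1** (Result for unique games). *Let $0<\varepsilon\le1/256$ and $m\ge2500\,n^\beta\ln k$. Given a level-$m$ solution of value at least $1-\varepsilon$ for a unique game on $n$ vertices, Algorithm 1 outputs a labeling of value at least*
$$\max\Big\{1-14\sqrt{K\varepsilon},\ \ \tfrac18e^{-24K\varepsilon}\Big\}.$$

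**Theorem 7.2** (Result for bounded width). *Let $c\in(0,1]$ and $m\ge256\,(2d/c)^{140}n^\beta\ln k$. Given a level-$m$ solution of value at least $c$ for a game of width $d$ on $n$ vertices, Algorithm 1 outputs a labeling of value at least $(c/2d)^{7K}$.*

The algorithm uses the following form of Cheeger's inequality, proved in Section 7.3. For a set $S$ with a labeling, $\operatorname{sat}(S)$ denotes the weight of the satisfied constraints with both endpoints in $S$.

**Lemma 7.3** (Sweep rounding). *Given a game and a family $q$ with $\|A[h_q]\|=\theta$, one can find in polynomial time a nonempty labeled set $S$ with $\operatorname{sat}(S)/\pi(S)\ge1-\sqrt{1-\theta^2}$.*

> **Algorithm 1** (Peeling).
> 1. Set $T:=V$.
> 2. While some constraint has both endpoints in $T$, form the game induced on $T$, normalize its weights, and restrict the solution to it. Apply Lemma 7.3 to every candidate and keep the labeled set $S$ with the largest ratio. Fix its labels and remove it from $T$.
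> 3. Label the remaining vertices arbitrarily.
> 4. For each pair of vertices, also form a labeling that is optimal for the constraints on that pair. Output the best labeling found.

We collect three estimates used in both proofs. All weights below are measured in the original game.

Let $\omega_i$ be the weight inside $T$ before iteration $i$, and put $\Delta_i:=\omega_i-\omega_{i+1}$. These decrements sum to $1$. Let $S_i$ be the chosen set and $\operatorname{sat}_i:=\operatorname{sat}(S_i)$. Let $\operatorname{vol}_i$ be the weight of the constraints $(x,y,R)$ with $x\in S_i$ and $y\in T$. The ratio in step 2 is $\rho_i=\operatorname{sat}_i/\operatorname{vol}_i$. Since $\operatorname{vol}_i\le\Delta_i\le2\operatorname{vol}_i-\operatorname{sat}_i$,
$$\operatorname{sat}_i\ge\tfrac12\rho_i\Delta_i,\qquad\Delta_i-\operatorname{sat}_i\le2(1-\rho_i)\Delta_i . \tag{7.1}$$

If Theorem 6.1 applies to the $i$-th induced game with parameter $b$, then Lemma 7.3 gives $\rho_i\ge1-\sqrt{1-e^{-6Kb}}$. Hence
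$$1-\rho_i\le\sqrt{6Kb},\qquad\rho_i\ge\tfrac12e^{-6Kb}. \tag{7.2}$$

Finally, if the solution has value at least $c$, then some pair of vertices contributes at least $c/n^2$ to it. The local distribution on that pair contains labels that do at least as well. So step 4 guarantees
$$\text{value}\ \ge\ c\,e^{-2Kb}\qquad\text{whenever }Kb\ge\ln n. \tag{7.3}$$

### 7.1 Unique games

*Proof of Theorem 7.1.* For $b\le1/64$ we have $256e^{140b}\le2500$, so $m$ is large enough for case (i) of Theorem 6.1. In the $i$-th induced game, the solution has value at least $1-\varepsilon/\omega_i$.

For the first bound, let $b:=2\varepsilon/\omega_i$. If $6Kb<1$, then $b\le1/64$, $Kb<\ln n$, and $1-b/2\ge e^{-b}$. So case (i) applies, and (7.2) gives
$$1-\rho_i\le\sqrt{12K\varepsilon/\omega_i}.$$
If $6Kb\ge1$, this inequality is trivial. By (7.1), the unsatisfied weight is at most
$$2\sqrt{12K\varepsilon}\,\sum_i\frac{\Delta_i}{\sqrt{\omega_i}}\le2\sqrt{12K\varepsilon}\int_0^1\frac{d\omega}{\sqrt\omega}\le14\sqrt{K\varepsilon}.$$

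For the second bound, let $b:=4\varepsilon\le1/64$. By (7.3), we may assume $Kb<\ln n$. As long as $\omega_i\ge1/2$, the induced solution has value at least $1-2\varepsilon\ge e^{-b}$, so $\rho_i\ge\frac12e^{-24K\varepsilon}$. These iterations remove weight at least $1/2$. By (7.1), they satisfy weight at least $\frac18e^{-24K\varepsilon}$. $\square$

### 7.2 Games of bounded width

*Proof of Theorem 7.2.* Let $b:=\ln(2d/c)$, so that $c/2\ge e^{-b}$. If $Kb\ge\ln n$, then (7.3) gives value at least $e^{-(2K+1)b}\ge e^{-7Kb}$.

Otherwise, consider the iterations with $\omega_i\ge1-c/2$. In each of them the induced solution has value at least $c/2\ge e^{-b}$. So case (ii) of Theorem 6.1 applies, and $\rho_i\ge\frac12e^{-6Kb}$. These iterations remove weight at least $c/2$. By (7.1), they satisfy weight at least
$$\tfrac c8\,e^{-6Kb}\ge e^{-(6K+3)b}\ge e^{-7Kb}. \qquad\square$$

### 7.3 Rounding tools

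Lemma 7.3 is standard. Versions for small $\theta$ are used in [Ste10b, DS14].

*Proof of Lemma 7.3.* We may assume $\theta>0$. Let $v\ge0$ be a unit top eigenvector of $A[h_q]$. Put $f:=v/\sqrt\pi$ and $w':=w\cdot h_q$. Then
$$\sum_x\pi(x)f(x)^2=1,\qquad\sum_\xi w'(\xi)f(x)f(y)=\theta,\qquad N:=\sum_\xi w'(\xi)\,\frac{f(x)^2+f(y)^2}2\in[\theta,1].$$
By Cauchy–Schwarz,
$$\sum_\xi w'(\xi)\min\{f(x)^2,f(y)^2\}=N-\tfrac12\sum_\xi w'(\xi)\,|f(x)-f(y)|\,(f(x)+f(y))\ge N-\sqrt{N^2-\theta^2}.$$
The right side decreases in $N$, so it is at least $1-\sqrt{1-\theta^2}$.

Let $S_z:=\{x:f(x)^2>z\}$. The left side above is the integral over $z>0$ of the $w'$-weight inside $S_z$, and $\int_0^\infty\pi(S_z)\,dz=1$. Hence some nonempty $S_z$ contains $w'$-weight at least $(1-\sqrt{1-\theta^2})\,\pi(S_z)$.

This weight is the expectation of $\operatorname{sat}(S_z)$ when each $x$ is labeled independently according to $q_x$. The method of conditional expectations finds a labeling that attains it. $\square$

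## A Proof of the conditioning lemma

*Proof of Lemma 6.3.* Draw $x,z_1,\dots,z_m$ independently from $\mu$. These are at most $m+1\le2m$ vertices, so their labels have a joint distribution. The chain rule for mutual information gives
$$\sum_{j=0}^{m-1}I\big(X_x;X_{z_{j+1}}\mid X_{z_1},\dots,X_{z_j}\big)=I\big(X_x;X_{z_1},\dots,X_{z_m}\big)\le\ln k .$$
Taking expectations, there are $j<m$ and a set $Z=\{z_1,\dots,z_j\}$ with
$$\mathbb E_{(x,y)\sim\mu\otimes\mu}\,I(X_x;X_y\mid X_Z)\le\frac{\ln k}m .$$
The nuclear norm of a matrix is at most the sum of the absolute values of its entries. So, for each labeling $\alpha$ of $Z$ with positive probability, Pinsker's inequality gives
$$\|C^\alpha_{xy}\|_*^2\le\Big(\sum_{a,a'}|C^\alpha_{xy}(a,a')|\Big)^2\le2\,I(X_x;X_y\mid X_Z=\alpha).$$
Averaging over $\alpha$, $x$, and $y$ proves the lemma. $\square$
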